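\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\TT{{\mathbb T}}
\def\ZZ{{\mathbb Z}}
\def\Th{\Theta}
\def\eps{\varepsilon}
\def\MGz{\text{MG}_0}
\def\cT{{\mathcal T}}
\def\cP{{\mathcal P}}
\def\cS{{\mathcal S}}
\def\cN{{\mathcal N}}
\def\cW{{\mathcal W}}
\def\cI{{\mathcal I}}
\def\cL{{\mathcal L}}
\def\cQ{{\mathcal Q}}
\def\cX{{\mathcal X}}
\def\jt{\langle\tau\rangle}
\DeclareMathOperator{\dv}{div}

\title[Non-uniqueness of smooth solutions to the MG equations]{On the non-uniqueness of smooth solutions to the magneto-geostrophic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

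\begin{document}

\begin{abstract}
We study the unforced, non-diffusive magneto-geostrophic equation on $\TT^3$. We construct an initial datum with a continuum of solutions that are $C^\infty$ in space and time, up to and including $t=0$. We also prove that, for every $j$, uniqueness fails in $C^j$ for an open and dense subset of the smooth data that are independent of $x_1$ and odd in $x_3$. Thus the ill-posedness of the equation in Sobolev spaces, known as a failure of Lipschitz dependence, occurs already at the level of uniqueness.
\end{abstract}

\maketitle

\section{Introduction}

An active scalar is transported by a divergence-free velocity which it determines through a linear constitutive law. When this law has order zero, as in the surface quasi-geostrophic and porous media equations, an $L^2$ estimate for the difference of two solutions shows that smooth solutions are unique. The estimate breaks down when the law is given by an unbounded, even multiplier. In this paper we show that for one such equation of geophysical origin uniqueness itself breaks down.

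The magneto-geostrophic equation was proposed by Moffatt \cite{Moffatt} to describe the buoyancy $\Th$ in the fluid core of the Earth. Its non-diffusive version, denoted by $\MGz$, is
\begin{equation}\label{eq:MG}
\partial_t\Th+U\cdot\nabla\Th=0,\qquad U=M\Th,
\end{equation}
on $\TT^3=({\mathbb R}/2\pi\ZZ)^3$. After a rescaling of time, the symbol of $M$ is $N(k)/D(k)$ for $k_3\neq0$, and $0$ for $k_3=0$, where
\begin{align}
D(k)&=k_3^2|k|^2+\mu^2k_2^4,\label{eq:D}\\
N(k)&=\big(k_2k_3|k|^2-\mu k_1k_2^2k_3,\ -k_1k_3|k|^2-\mu k_2^3k_3,\ \mu k_2^2(k_1^2+k_2^2)\big).\label{eq:N}
\end{align}
The parameter $\mu>0$ is arbitrary; it equals $\beta^2/(2\Omega\eta)$ in the notation of \cite{FV}. We have $k\cdot N(k)=0$, and the symbol is unbounded near the $k_1$-axis. The model requires $\Th$ to have zero vertical mean, and all our solutions will be odd in $x_3$. We also write $D$ and $N$ for the fourth order differential operators with symbols \eqref{eq:D}--\eqref{eq:N}. Then
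\begin{equation}\label{eq:potential}
M(D\phi)=N\phi\qquad\text{for every $\phi$ which is odd in $x_3$.}
\end{equation}

With diffusion the equation is globally well-posed \cite{FV0}. For $\MGz$, Friedlander and Vicol \cite{FV} proved local existence and uniqueness of real-analytic solutions, and showed that there is no Lipschitz solution map between Sobolev spaces. Friedlander, Suen, and Wang \cite{FSW} extended the latter result to data in every non-analytic Gevrey class. Well-posedness can be recovered by confining the Fourier support of the solution to suitable planes or lines; see \cite{FRV} for fractional diffusion, and Lear \cite{Lear}. The ill-posedness arguments of \cite{FV,FSW} are by contradiction, and do not decide whether smooth solutions are unique. Non-uniqueness was proved for bounded weak solutions by Shvydkoy \cite{Shvydkoy}, and in $C^\alpha$ with $\alpha<1/13$ by Isett and Vicol \cite{IV}.

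We prove that uniqueness fails for $\MGz$ in the class $C^\infty(\TT^3\times[0,T])$ (Theorem~\ref{thm:smooth}). The datum does not depend on $x_1$, while the solution does so at arbitrarily small times. In $C^j$, for any finite $j$, the same symmetry breaking occurs for an open and dense set of $x_1$-independent odd data, which contains trigonometric polynomials (Theorem~\ref{thm:generic}).

The mechanism is transient growth, of the kind found by Orr \cite{Orr} in shear flows. On a background $(\theta,u)$, the amplitude of a short wave with wave vector $\xi$ is damped at the rate $\nabla\theta\cdot N(\xi)/D(\xi)$, which for $\xi$ near $e_1$ is roughly $-\partial_2\theta/\xi_3$. The shear $\partial_3u_1$ sweeps $\xi_3$ through zero at some time $s$, and away from this time the amplitude behaves like $|t-s|^{-A}$, with $A=\partial_2\theta/\partial_3u_1$. For $A>0$ the wave is a pulse, and we use its mean flux to cancel errors in the equation. If $A$ is large the tails of the pulse are very small, and the resulting iteration converges in $C^j$. To reach $C^\infty$ we take a background with $A\approx1/t$. At a positive time $A$ is finite, and cutting off the tails there would limit the regularity. We therefore follow the tails back to a time at which $A$ is large, and generate them by a second family of pulses.

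Several ingredients are borrowed. Storing a flux in a subsolution and replacing it by oscillations is the method of Nash \cite{Nash1} and of De Lellis and Sz\'ekelyhidi \cite{DS}. We keep different waves on disjoint sets, as in \cite{DaSz}, and handle the loss of derivatives by smoothing, as in \cite{Nash2}. Lemma~\ref{lem:slow}(ii) is in the spirit of Gromov's algebraic inversion of underdetermined operators \cite{Gromov}. Pulses amplified by shear are used to correct a residual in recent work on blow-up for the forced Navier--Stokes equations; see Lei and Ren \cite{LR}. Cascades in which higher frequencies generate lower ones give non-uniqueness for the Navier--Stokes equations in \cite{CP,CDP}, with solutions that are not smooth at the time of branching. Lastly, M\'etivier \cite{Metivier} showed by means of specially constructed systems that Holmgren's theorem fails for nonlinear analytic equations; see also \cite{Hormander}.

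\section{Non-uniqueness for the non-diffusive equations}

\subsection{Failure of uniqueness in $C^\infty$ and in $C^j$}
Let $\cX$ be the Fr\'echet space of smooth functions on $\TT^3$ that are independent of $x_1$ and odd in $x_3$. For each $\Th_0\in\cX$ there is a local smooth solution of \eqref{eq:MG} which is independent of $x_1$ (cf.~Lemma~\ref{lem:planar}). We call it the \emph{planar solution}. Our main results are the following.

\begin{theorem}[\bf Non-uniqueness of smooth solutions]\label{thm:smooth}
There exist $\Th_0\in\cX$, $T>0$, and a solution of \eqref{eq:MG} with datum $\Th_0$, such that $\Th$ is odd in $x_3$,
\[
\Th,U\in C^\infty(\TT^3\times[0,T]),
\]
and $\Th(\cdot,t)$ depends on $x_1$ for a sequence of times $t\to0$. In particular, the translates $\Th(x+\lambda e_1,t)$ give a continuum of distinct smooth solutions with the same datum.
\end{theorem}

\begin{theorem}[\bf Generic non-uniqueness in $C^j$]\label{thm:generic}
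For every $j\geq1$ there is an open and dense subset of $\cX$ such that each $\Th_0$ in it has the following property. For some $T>0$ and every $T'\in(0,T)$, there is a solution of \eqref{eq:MG} with datum $\Th_0$, odd in $x_3$, with $\Th,U\in C^j(\TT^3\times[0,T])$, which depends on $x_1$ at some time in $(0,T')$.
\end{theorem}

\begin{remark}[\bf Consequences and limitations]
Since $\lambda\Th(x,\lambda t)$ is again a solution, the datum in Theorem~\ref{thm:smooth} may be taken arbitrarily small, and $T$ arbitrarily large. Hence the notion of $(X,Y)$ well-posedness used in \cite{FV} fails for every pair of Sobolev spaces even if all continuity requirements are dropped from it. By Baire's theorem, a generic element of $\cX$ has non-unique $C^j$ solutions for all $j$. We do not know whether uniqueness fails in Gevrey classes, or in $C^\infty$ for analytic data.
\end{remark}

Both theorems follow from a local criterion. For a function $\theta$, define $d_1,\dots,d_4$ by
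\begin{equation}\label{eq:di}
D(f\circ\theta)=\sum_{i=1}^4d_i\,f^{(i)}(\theta)\qquad\text{for all smooth }f,
\end{equation}
and let $W=\det\big((V\cdot\nabla)^{i-1}d_l\big)_{i,l=1}^4$, where $V=e_1\times\nabla\theta$. Thus $W$ is a polynomial in the derivatives of $\theta$. A point $x_*$ of the layer ${\mathbb S}=\TT^2\times(0,\pi)$ is \emph{regular} for $\theta$ if $\partial_2\theta\,\partial_3\theta\,W\neq0$ at $x_*$.

\begin{theorem}[\bf A criterion for non-uniqueness]\label{thm:criterion}
Let $x_*$ be regular for $\Th_0\in\cX$, and let $U^0$ be the velocity of the planar solution.
\begin{enumerate}
\item[(a)] For each $j$ there is a number $A_j$, depending only on $j$, such that the conclusion of Theorem~\ref{thm:generic} holds if $0<\partial_3U^0_1(x_*,0)/\partial_2\Th_0(x_*)<1/A_j$.
\item[(b)] The conclusion of Theorem~\ref{thm:smooth} holds if $\nabla U_1^0(\cdot,0)=0$ near $x_*$ and $\partial_t\partial_3U^0_1(x_*,0)/\partial_2\Th_0(x_*)>0$.
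\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
Choose $\phi_0\in\cX$ equal to $x_2^5/(120\mu^2)+e^{x_3}$ on an open set $B\subset{\mathbb S}$, and let $\Th_0=D\phi_0$. On $B$, at $t=0$, we have by \eqref{eq:potential}
\[
\Th_0=x_2+e^{x_3},\qquad U^0=(0,0,x_2/\mu),\qquad\partial_t\Th=-x_2e^{x_3}/\mu .
\]
With $e=e^{x_3}$ we find $(d_1,\dots,d_4)=(e,\,7e^2,\,6e^3+e,\,e^4+e^2+\mu^2)$ and $W=504\,e^6(e^4-\mu^2)$. So the regular points are dense in $B$. Moreover,
\[
D\,\partial_t\partial_3U^0_1=\partial_3N_1\partial_t\Th=-e^{x_3}/\mu\neq0\qquad\text{on }B,
\]
so $\partial_t\partial_3U_1^0(x_*,0)\ne0$ at some regular $x_*\in B$. Replacing $\Th_0$ by $-\Th_0$ changes the sign of $\partial_2\Th_0$ but not that of $\partial_tU^0(\cdot,0)$. Hence (b) applies to one of $\pm\Th_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
The set of data to which (a) applies at some point is open. Let $\Th_0\in\cX$. The function $\partial_3M_1\Th_0$ has zero mean in $x_2$, so it vanishes at some $x_*\in{\mathbb S}$. We perturb $\Th_0$ by $D\psi$, with $\psi\in\cX$. On $\{k_1=0\}$ the polynomials $k_2D$ and $k_3N_1$ are linearly independent, so the values of $\partial_2D\psi$ and $\partial_3N_1\psi$ at $x_*$ can be prescribed independently. An arbitrarily small perturbation therefore achieves the inequalities in (a). Since $D$ maps the polynomials in $(x_2,x_3)$ onto themselves, any finite jet of $D\psi$ at $x_*$ can be prescribed. By the previous proof $W$ is not the zero polynomial, so a much smaller perturbation makes $x_*$ regular.
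\end{proof}

\subsection{Subsolutions and approximate solutions}\label{sec:setting}
We turn to Theorem~\ref{thm:criterion}. The equation is invariant under $(x_1,x_2)\mapsto(-x_1,-x_2)$, so we may assume that $c_0:=\partial_2\Th_0(x_*)/2>0$. We set
\[
\varpi(t)=\partial_3U_1^0(x_*,0)\ \text{ in case (a)},\qquad\varpi(t)=t\,\partial_t\partial_3U_1^0(x_*,0)\ \text{ in case (b)}.
\]
We work in ${\mathbb S}$, and scalar functions supported there are extended oddly in $x_3$. All $C^i$ norms are taken in space and time.

Let $\varrho^\flat$ be a small function of $(x_2,x_3,t)$. Lemma~\ref{lem:planar} provides $x_1$-independent functions $\bar\Th$, $\bar U=M\bar\Th$, and Lagrangian labels $a=(a_2,a_3)$ for $\bar U$, such that
\begin{equation}\label{eq:sub}
\partial_t\bar\Th+(\bar U+\nabla\varrho\times e_1)\cdot\nabla\bar\Th=0,\qquad\varrho=\varrho^\flat(a,t),\qquad\bar\Th(\cdot,0)=\Th_0 .
\end{equation}
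The extra term is the divergence of the flux $\varrho\,e_1\times\nabla\bar\Th$. We shall take $\varrho$ to be a series, and replace its terms one at a time by oscillations. Let
\[
z=\Th_0(a)-\Th_0(x_*),\qquad p=a_3-x_{*3},
\]
and let $\cT(r)$ be the tube $\{|z|\le r,\ |p|\le r\}$ issuing from the $x_1$-circle through $x_*$. To simplify the notation, in ${\mathbb S}$ we subtract the constant $\Th_0(x_*)$ from $\bar\Th$.

Let $\phi$ be supported in a tube and vanish near $t=0$, and let $\varrho'$ be the part of $\varrho$ not yet removed. We write
\begin{equation}\label{eq:state}
\theta=\bar\Th+D\phi,\qquad u=\bar U+N\phi+\nabla\varrho'\times e_1,\qquad D_t=\partial_t+u\cdot\nabla,\qquad F[\phi,\varrho']=D_t\theta .
\end{equation}
Then $F[0,\varrho]=0$, and by \eqref{eq:potential} our goal is to achieve $F[\phi,0]=0$. Smooth solutions preserve the distribution function of $\theta$, so we must also keep track of
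\[
E[\phi](\eta,t)=\int_{\mathbb S}\big((\theta-\eta)_+-(\bar\Th-\eta)_+\big)\,dx .
\]
Since the velocities are divergence-free and tangent to $\partial{\mathbb S}$,
\begin{equation}\label{eq:E}
\partial_tE[\phi]=\int_{\{\theta>\eta\}}F[\phi,\varrho']\,dx .
\end{equation}
For $g$ supported in the tube we denote its integral over a level surface by $\cI g(\eta,t)=-\partial_\eta\int_{\{\theta>\eta\}}g\,dx$.

We now fix a small $r_0$, and a function $\zeta_0\geq0$ in $C_c^\infty(-r_0,r_0)$ of integral one. We then fix $T$ and $c_*$ so small that the following hold in $\cT(4r_0)$ for $0\le t\le T$, whenever $\|\phi\|_{C^8}\le c_*$ and the $C^{12}$ norms of the terms of $\varrho^\flat$ add up to at most $c_*$.
\begin{enumerate}
\item[(G1)] $\partial_2\theta\ge c_0$, $|\partial_3\theta|\gtrsim1$, and $(x_1,\theta,p)$ are coordinates whose range contains $\{|\theta|,|p|\le3r_0\}$. The first coordinate vector field is within $1/10$ of $e_1$, and $|\theta-z|\le r_0/2$.
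\item[(G2)] The Gram matrix ${\mathcal G}_{il}=\cI(\zeta_0(p)d_id_l)$ is uniformly positive definite for $|\eta|\le3r_0$.
\item[(G3)] $\varpi/2\le\partial_3u_1\le2\varpi$, $|\nabla u_1|\le C_0\varpi$, and $|\nabla u|\le C_0$.
\end{enumerate}
This is possible by continuity. For (G2), note that $W\neq0$ makes $d_1,\dots,d_4$ linearly independent on the level curves of $\Th_0$. For (G3) in case (b), note that $u_1-U_1^0$ is small in $C^2$ and vanishes at $t=0$. We also require that $5\varpi(T)\le c_0$, and that $T$ is small in terms of $C_0$, as specified in Lemma~\ref{lem:growth}.

The terms of $\varrho$ will have the following form. Fix a smooth nondecreasing $f_0$ with $f_0(v)=0$ for $v\le0$ and $f_0(v)=v-1$ for $v\ge2$. Given a radius $r$ and a width $d$, let $\omega_*(z)=\exp(-f_0((|z|-r)/d^2))$, and let $\chi_*$ be a cutoff equal to $1$ for $|z|\le r+d$ and to $0$ for $|z|\ge r+2d$. Given also $\delta>0$ and a weight $0<\omega_0(t)\lesssim1$, put
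\begin{equation}\label{eq:piece}
\omega=\omega_0(t)\,\omega_*(z)\,\omega_*(p),\qquad\varrho_\delta=\delta\,\omega^2\chi_*(z)\chi_*(p).
\end{equation}
The next proposition removes one such term and, at the same time, any much smaller error. It is proved in Section~\ref{sec:pulses}.

\begin{proposition}[\bf The correction step]\label{prop:correct}
For every $R\in{\mathbb N}$ there is an integer $J(R)$, depending only on $R$, with the following property. Fix $m\ge0$ and $c>0$. Let $\Lambda$ be a large integer, and let
\[
\sigma=\Lambda^{-40},\quad n=\sigma^{-7},\quad K=n^{10},\quad0<\delta\le K^{-20},\quad\Lambda^{-1/4}\le d\le\Lambda^{-c},\quad r_0\le r\le2r_0 .
\]
Let $I=[t_-,t_+]\subset[c,T]$ have length at least $c$, and assume that
\[
A:=\frac{c_0}{5\varpi(t_+)}\ge2m+1 .
\]
Let $\theta,u$ be as in \eqref{eq:state} and satisfy {\rm(G1)--(G3)}. Suppose that $\phi$ and $F=F[\phi,\varrho'+\varrho_\delta]$ are supported in $\cT(r)$, and that on $I$, for derivatives of order $i\le J(R)$,
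\begin{enumerate}
\item[(H1)] $\|(\theta,u,z,p)\|_{C^i}\lesssim1+\Lambda^{(i-4)/2}$;
\item[(H2)] $|\theta-z|+|D_tz|+|D_tp|\le\Lambda^{-1}$ in $\cT(4r_0)\setminus\cT(r)$;
\item[(H3)] $|\partial_t^i\omega_0|\lesssim\Lambda^{i/2}\omega_0$, and $|\partial_t\omega_0|\le m\,\omega_0/(t-t_-)$;
\item[(H4)] $|\partial^iF|+|\partial^iE[\phi]|\lesssim\delta\sigma^2\Lambda^i\omega_0^2$.
\end{enumerate}
Then on $I'=[t_-+5\Lambda^{-1/2},t_+-5\Lambda^{-1/2}]$ there is a function $\tilde\phi$, supported in $\cT(r+4d)$, such that
\begin{gather}
|\partial^i\tilde\phi|\lesssim\delta^{1/2}\omega_0K^i\qquad(i\le R),\label{eq:size}\\
\|F[\phi+\tilde\phi,\varrho']\|_{C^R}+\|E[\phi+\tilde\phi]\|_{C^R}\lesssim\Lambda^{-R}.\label{eq:small}
\end{gather}
At each time $t\in I'\cap(2\pi/n)\ZZ$, the oscillation of $D\tilde\phi$ on the circle $\{z=p=0\}$ is $\gtrsim\delta^{1/2}\omega_0(t)$. The implicit constants and the lower bound on $\Lambda$ depend only on $R,m,c$, the constants in the hypotheses, and the quantities fixed above.
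\end{proposition}

\subsection{The iteration}
We may assume that $J(R)$ is increasing. Let $L=3\cdot10^8$. To each \emph{level} $j\ge10$ we attach the numbers
\begin{gather*}
h=h_j=10^{10}j,\qquad R_B=Lh,\qquad R_A=Lh+J(R_B),\qquad J_j=J(R_A)+h+1,\\
\nu_j=100(J_{j+1}+6),\qquad m_j=2L\nu_j,
\end{gather*}
and a time $T_j\le T/6$ such that
\begin{equation}\label{eq:Tj}
c_0\ge5\varpi(2T_j)(6m_j+1).
\end{equation}
In case (b) such times exist for all $j$, and we take $T_{j+1}\le T_j/2$. In case (a) we use a single level. There \eqref{eq:Tj} holds, with $T_j$ as small as we wish, as soon as $\partial_2\Th_0/\partial_3U_1^0\ge10(6m_j+1)$ at $(x_*,0)$.

One step of the iteration has as parameters a level $j$, a small number $\eps$, a radius $r$, and two times $t^-<t^+$. Put $d=\eps^{1/\nu_j}$ and $t_0=t^--5d$. The step removes two terms of $\varrho$.
\begin{itemize}
\item $\varrho^A$ is given by \eqref{eq:piece} with $\delta=\eps^{1/2}$, radius $r+d$, and $\omega_0=1$. It is multiplied by a cutoff which is $0$ for $t\le t_0+d$ and $1$ for $t\ge t_0+2d$.
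\item $\varrho^B$ is given by \eqref{eq:piece} with $\delta=\eps^{1/8}$, radius $r+5d$, and
\begin{equation}\label{eq:omegaB}
\omega_0=\Big(\frac{v+d}{(1+v)^2}\Big)^{m_j},\qquad v=\frac{t-t_0}d .
\end{equation}
It is multiplied by a cutoff which is $1$ on $[t_0,2T_j]$ and is supported in $[t_0-d^2/2,3T_j]$.
\end{itemize}
These are explicit functions of $(a,t)$, and each derivative costs at most $Cd^{-2}$. Hence, for small $\eps$,
\begin{equation}\label{eq:rhosmall}
\|\varrho^{A\flat}\|_{C^{J_{j+1}+6}}+\|\varrho^{B\flat}\|_{C^{J_{j+1}+6}}\le\eps^{1/10}.
\end{equation}

\begin{lemma}\label{lem:step}
For each level $j$ there is $\eps_j^*>0$ such that the following holds for $\eps\le\eps_j^*$. Assume that $r_0\le r\le2r_0-9d$, $T_j/2+6d\le t^-\le T_j$, and $T/2+2d\le t^+\le T$. Let $\varrho'=\varrho^A+\varrho^B+\varrho''$, with $\|\varrho''^\flat\|_{C^1}\le\eps^{1/10}$. Assume that the $C^{J_j}$ norms of $\bar\Th$, $\bar U$, $a$, and of all sums of terms of $\varrho$, are at most $\eps^{-3/h}$. Suppose that $\phi$ and $\varrho-\varrho'$ are supported in $\cT(r)\cap\{t\ge t^-\}$, and that on $[0,t^+]$
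\[
\|F[\phi,\varrho']\|_{C^0}\le\eps,\qquad\|\phi\|_{C^h}\le\eps^{-1},\qquad\|\phi\|_{C^8}\le c_*/2 .
\]
Then there is $\phi'$ such that $\phi'$ and $\varrho-\varrho''$ are supported in $\cT(r+9d)\cap\{t\ge t^--6d\}$, and on $[0,t^+-2d]$
\[
\|F[\phi',\varrho'']\|_{C^0}\le\eps^L,\qquad\|\phi'\|_{C^{2h}}\le\eps^{-L},\qquad\|\phi'-\phi\|_{C^j}\le\eps^{1/20}.
\]
Moreover, at some time $t\le T_j$ the oscillation of $D\phi'$ on an $x_1$-circle is at least $\eps^{1/15}$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
Implicit constants may depend on $j$. Let
\[
\ell=\eps^{3/h},\qquad\Lambda_A=\lceil\ell^{-2}\rceil,\qquad K_A=\Lambda_A^{2800},\qquad\Lambda_B=K_A^2,\qquad K_B=\Lambda_B^{2800}.
\]
Then $\ell\ll d^2$, and
\begin{equation}\label{eq:KB}
K_B\le\eps^{-10^8/h}=\eps^{-1/(100j)}\le\eps^{-1/1000}.
\end{equation}
Outside the supports of $\phi$ and $\varrho-\varrho'$, the quantities in (H2) are $O(\eps^{1/10})$, by Lemma~\ref{lem:planar}. Thus (H2) holds in both applications of Proposition~\ref{prop:correct} below. So do the conditions on $\delta$ and $d$, by \eqref{eq:KB}. All the functions that we construct have $C^8$ norm at most $c_*$.

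\emph{Smoothing.} Mollify $\phi$ in $(x,t)$ at scale $\ell$, using a compactly supported kernel whose moments of orders $1,\dots,h-1$ vanish. The result $\phi_\ell$ is supported in $\cT(r+d)\cap\{t\ge t_0+4d\}$, and
\[
\|\phi_\ell-\phi\|_{C^i}\lesssim\ell^{h-i}\eps^{-1}\le\eps\quad(i\le h/3),\qquad\|\phi_\ell\|_{C^i}\lesssim1+\ell^{8-i}\quad(i\geq0).
\]
Hence (H1) holds with $\Lambda=\Lambda_A$. The error $F=F[\phi_\ell,\varrho']$ satisfies $\|F\|_{C^0}\lesssim\eps$ and $\|F\|_{C^{J_j-1}}\lesssim\ell^{1-J_j}$. As $J_j-1\ge h$, interpolation gives $\|F\|_{C^i}\lesssim\eps\Lambda_A^i$ for $i<J_j$. By \eqref{eq:E} and (G1), the same bound holds for $E[\phi_\ell]$. This gives (H4) with $\delta=\eps^{1/2}$.

\emph{Removal of $\varrho^A$.} Apply Proposition~\ref{prop:correct} on $[t_0+2d,t^+-d]$, with $\Lambda=\Lambda_A$, $R=R_A$, and $m=0$. Multiply the correction by a cutoff which is $0$ for $t\le t_0+3d$ and $1$ for $t\ge t_0+4d$, and add it to $\phi_\ell$. Call the result $\phi^A$, and let $F^A=F[\phi^A,\varrho^B+\varrho'']$. Both are supported in $\cT(r+5d)$. For $i\le J(R_B)$ we have
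\begin{equation}\label{eq:FA}
|\partial^iF^A|+|\partial^iE[\phi^A]|\lesssim
\begin{cases}
0,&t\le t_0+d,\\
\eps^{1/4}K_A^{5+i},&t_0+d\le t\le t_0+4d,\\
\eps^{6L},&t_0+4d\le t\le t^+-2d.
\end{cases}
\end{equation}
The second line follows from \eqref{eq:size} and \eqref{eq:E}, and the third from \eqref{eq:small}.

\emph{Removal of $\varrho^B$.} On $[t_0,2T_j]$ the weight \eqref{eq:omegaB} satisfies (H3) with $m=3m_j$. It is comparable to $1$ on $[t_0+d,t_0+4d]$, and it is $\gtrsim d^{m_j}=\eps^{2L}$ on the whole interval. Therefore \eqref{eq:FA} and \eqref{eq:KB} give (H4), with $\delta=\eps^{1/8}$ and $\Lambda=\Lambda_B$. Condition (H1) follows from \eqref{eq:size}, and $A\ge2m+1$ from \eqref{eq:Tj}. Apply Proposition~\ref{prop:correct} on $[t_0,2T_j]$ with $R=R_B$. Multiply the correction by a cutoff which is $1$ on $[t_0+d^2,3T_j/2]$ and is supported in $[t_0+d^2/2,7T_j/4]$, and add it to $\phi^A$. This defines $\phi'$.

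Where the last cutoff equals $1$, the new error is $O(\eps^{6L})$. Elsewhere $\omega_0\lesssim\eps^{2L}$ on the support of $\varrho^B$, and $F^A=O(\eps^{6L})$, so the new error is $O(\eps^{2L}K_B^5)$. This is at most $\eps^L$. By \eqref{eq:size} and \eqref{eq:KB},
\[
\|\phi'\|_{C^{2h}}\lesssim K_B^{2h}\le\eps^{-2\cdot10^8},\qquad\|\phi'-\phi\|_{C^j}\lesssim\eps^{1/16}K_B^j\le\eps^{1/16-1/100}.
\]
Finally, $\phi^A=0$ on $[t_0+d,t_0+2d]$, and at some time in this interval $D\phi'$ has oscillation $\gtrsim\eps^{1/16}$. Taking $\eps$ small absorbs the constants.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
We choose all the parameters first. Let $\eps_q=\eps_0^{L^q}$. Step $q$ has a level, to be chosen, and removes $\varrho_q=\varrho_q^A+\varrho_q^B$. By a norm of $\varrho_q^\flat$ we mean the sum of the norms of its two terms. We start with $r=r_0$ and $t^+=T$. After each step $(r,t^-,t^+)$ is replaced by $(r+9d,t^--6d,t^+-2d)$. When level $j$ begins, $t^-$ is reset to $T_j$.

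We say that level $j$ \emph{may begin} at step $q$ if $\eps_q\le\eps_j^*$, if \eqref{eq:rhosmall} holds at this level for all $\eps\le\eps_q$, and if
\begin{equation}\label{eq:switch}
\sum_{q'\ge q}\eps_{q'}^{1/\nu_j}\le2^{-j}\min\{r_0,T_j\},\qquad
H_{J_j}\Big(1+\sum_{q'<q}\|\varrho_{q'}^\flat\|_{C^{J_j+6}}\Big)\le\eps_q^{-3/h_j}.
\end{equation}
Here $H_J$ is the function of Lemma~\ref{lem:planar}. Take $\eps_0$ so small that the first level may begin at $q=0$, and $\sum_q\eps_q^{1/20}\le\min\{1,c_*/2\}$. In case (a), to obtain $C^j$ solutions, we stay at the level $\max\{10,j+4\}$ forever; this determines $A_j$. In case (b) we start at level $10$, and pass from $j$ to $j+1$ at the first later step at which level $j+1$ may begin. Such a step exists: while we remain at level $j$, the argument of $H_{J_{j+1}}$ stays bounded by \eqref{eq:rhosmall}.

Now let $\varrho^\flat=\sum_q\varrho_q^\flat$, and solve \eqref{eq:sub}. In case (b), $\varrho^\flat$ and the subsolution are $C^\infty$, by \eqref{eq:rhosmall}. In both cases \eqref{eq:rhosmall} and \eqref{eq:switch} give the hypotheses of Lemma~\ref{lem:step} on $r$, $t^\pm$, and the subsolution, at every step. Since $h_{j+1}\le2h_j$, the lemma can be iterated, starting from $\phi_0=0$.

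The resulting sequence $\phi_q$ converges on $[0,T/2]$ in $C^j$, for every level $j$ that is reached. The limit $\phi$ satisfies $F[\phi,0]=0$, and $\phi(\cdot,0)=0$. Thus $\Th=\bar\Th+D\phi$ solves \eqref{eq:MG} with datum $\Th_0$, and $U=\bar U+N\phi$. The oscillation $\eps_q^{1/15}$ created at step $q$ is changed by $O(\eps_q^{L/20})$ in all later steps. Hence $\Th$ depends on $x_1$ at some time $t\le T_j$, for every level $j$ that is reached. Renaming $T/2$ as $T$ completes the proof.
\end{proof}

\section{The correction by amplified pulses}\label{sec:pulses}

In this section we prove Proposition~\ref{prop:correct}. We work in $\cT(3r_0)$, for $t\in I_1=[t_-+\Lambda^{-1/2},t_+]$. A quantity is called \emph{negligible} if, for any prescribed $R'$, it is $O(\Lambda^{-R'})$ in $C^{R'}$ once the number of steps in the construction is large in terms of $R'$. All numbers of steps will depend only on $R$, and each step uses finitely many derivatives. This determines $J(R)$, and we do not count derivatives further.

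With $F$ as in the proposition, we have
\begin{equation}\label{eq:residual}
F[\phi+\tilde\phi,\varrho']=F-\dv(\varrho_\delta\,e_1\times\nabla\theta)+\cL\tilde\phi+\cQ\tilde\phi,
\end{equation}
where $\cL\tilde\phi=D_tD\tilde\phi+N\tilde\phi\cdot\nabla\theta$ and $\cQ\tilde\phi=\dv(N\tilde\phi\,D\tilde\phi)$.

Let $X(s)$ be the position at time $s$ of the particle of the flow of $u$ which is at $x$ at time $t$. By (H1), its derivatives of order $i\ge1$ are $O(\Lambda^{(i-1)/2})$. By (H2), $\max\{|z|,|p|,r\}$ changes by $O(\Lambda^{-1})$ along a trajectory, and $\omega_*(z)\omega_*(p)$ changes by a bounded factor. With (H3) this gives, for $s,t\in I_1$,
\begin{equation}\label{eq:weight}
\frac{\omega(X(s),s)}{\omega(x,t)}\lesssim\max\Big\{\frac{t-t_-}{s-t_-},\frac{s-t_-}{t-t_-}\Big\}^m\le(1+\Lambda|t-s|)^m .
\end{equation}
Since $\theta$ has no critical points, (H2) implies that $|\theta|\le r+\Lambda^{-1}$ in $\cT(r)$. Hence $\omega\approx\omega_0\,\omega_*(\theta)\omega_*(p)$, and $E[\phi]$ is supported in $|\eta|\le r+\Lambda^{-1}$.

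\subsection{Transient growth for the linearized equation}
Define ${\mathbb R}/2\pi\ZZ$-valued phases $Y$ and $K\Phi_\pm(\cdot\,;s)$ by
\[
D_tY=0,\quad Y|_{t=t_-}=x_1,\qquad\qquad D_t\Phi_\pm=0,\quad\Phi_\pm|_{t=s}=x_1\pm\sigma x_2 .
\]
This makes sense because $K$ and $K\sigma$ are integers. Let $\xi=\nabla\Phi_\pm$, $\tau=t-s$, and $\jt=(\sigma^4+\tau^2)^{1/2}$. We write $M(\xi)$ for the rational function $N(\xi)/D(\xi)$, also when $\xi_3=0$, and we set
\[
\gamma=\nabla\theta\cdot M(\xi),\qquad\gamma_Y=\nabla\theta\cdot M(\nabla Y),\qquad\Gamma=\int_s^t\gamma\,dt' .
\]
All time integrals are taken along trajectories.

Pulses with different peak times $s$ will occupy disjoint slabs. To describe this we use \emph{profiles} $g(x,t,y,y',\vartheta)$, which are $2\pi$-periodic in the last three variables. For $0<y'<2\pi$ we put
\[
s=y-y'/n \pmod{2\pi},
\]
and we choose the sign $+$ if $y'<\pi$, and the sign $-$ if $y'>\pi$. In this way $\xi$, $\gamma$, and $\Gamma$ become functions of the profile variables. Let $\cP$ be the class of profiles that satisfy, where they are defined and uniformly in $\Lambda$,
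\[
|\partial_x^\beta(\partial_t+\partial_y)^i\partial_y^l\partial_{y'}^{l'}\partial_\vartheta^{l''}g|\lesssim\Lambda^{|\beta|+i}\sigma^{-3l}.
\]
Note that $\partial_t+\partial_y$ annihilates $\tau$. Because of this derivative, the average in $y$ of an element of $\cP$ varies in time only at frequency $\Lambda$.

\begin{lemma}\label{lem:growth}
For $s,t\in I_1$ we have
\[
D(\xi)^{-1}\in\jt^{-2}\cP,\qquad M(\xi)\in\jt^{-1}\cP,\qquad e^{-\Gamma}\in(\sigma^2/\jt)^A\cP,\qquad D(\nabla Y)^{-1}\in\Lambda\cP .
\]
For $t'\le t$ in $I_1$ we have
\begin{equation}\label{eq:dampY}
\exp\Big(-\int_{t'}^t\gamma_Y\Big)\lesssim\Big(\frac{t'-t_-}{t-t_-}\Big)^A,
\end{equation}
and each derivative $\partial_x$ or $\partial_t+\partial_{t'}$ of the left side costs a factor $\Lambda$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:growth}]
Along a trajectory $\dot\xi=-(\nabla u)^T\xi$. Let $\xi^0$ be the solution with $\xi^0(s)=e_1$, and let $\Pi=\int_s^t\varpi$. By (G3) and Gr\"onwall's inequality, $\xi^0-e_1=O(\tau)$ and $\xi_2^0,\xi_3^0=O(\Pi)$. Hence $\xi_3^0=-\int_s^t\partial_3u_1\,dt'+O(T\Pi)$. These constants depend only on $C_0$, and we take $T$ so small that $|\xi^0-e_1|\le1/10$ and $1/3\le-\xi_3^0/\Pi\le3$. Since $\xi=\xi^0\pm\sigma(e_2+O(\tau))$, for large $\Lambda$ we obtain
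\begin{equation}\label{eq:xi}
\xi_1\ge4/5,\qquad\xi_2=\pm\sigma+O(\tau),\qquad\varpi(t_-)/4\le-\xi_3/\tau\le4\varpi(t_+).
\end{equation}
Thus $\xi_3=O(\jt)$, $\xi_2=O(\jt^{1/2})$, $D(\xi)\approx\jt^2$, and $N(\xi)=O(\jt)$.

The vector $(\xi-e_1\mp\sigma e_2)/\tau$ is an average of $-(\nabla u)^T\xi$ along the trajectory, so each of its derivatives in $(x,t,s)$ costs $\Lambda^{1/2}$. Consequently, in the four bounds above, $\partial_x$ and $\partial_t+\partial_s$ cost $\Lambda^{1/2}$, and $\partial_s$ costs $\sigma^{-2}$. This proves the first two claims. Writing $\Gamma$ as an integral over $t'=s+\lambda\tau$, $0\le\lambda\le1$, we see that its derivatives are bounded by the same costs times $\log(1/\sigma)$. The logarithm is absorbed by the larger costs allowed in $\cP$.

For $|\tau|\le\sigma^2$ we have $\gamma=O(\sigma^{-2})$, so $\Gamma=O(1)$. For $|\tau|\ge\sigma^2$, \eqref{eq:D}--\eqref{eq:N} and \eqref{eq:xi} give
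\[
\gamma=-\frac{\xi_1\partial_2\theta}{\xi_3}+O\Big(1+\frac{\sigma^2}{\tau^2}\Big),\qquad-\frac{\tau\,\xi_1\partial_2\theta}{\xi_3}\ge A .
\]
The error has a bounded integral. Hence $\Gamma\ge A\log(\jt/\sigma^2)-C$ for both signs of $\tau$, which proves the third claim.

The same computation applies to $Y$, with $\sigma=0$ and $s=t_-$. It gives $D(\nabla Y)\approx(t-t_-)^2\ge\Lambda^{-1}$ and $\gamma_Y\ge A/(t-t_-)-C$. The derivatives of $\gamma_Y$ of order $i\ge1$ are $O(\Lambda^{(i+1)/2})$, hence $O(\Lambda^i)$. The remaining claims follow.
\end{proof}

\subsection{The oscillatory part of the equation}
For $i=1,2,3$, let $\chi_i(t)$ be a cutoff that vanishes within distance $i\Lambda^{-1/2}$ of the ends of $I$, and equals $1$ at distance at least $(i+1)\Lambda^{-1/2}$ from them. Let $\chi^*$ be a cutoff equal to $1$ on $[-r-2d,r+2d]$ and supported in $[-r-3d,r+3d]$. Put
\[
\tilde\chi_2=\chi_2(t)\chi^*(\theta)\chi^*(p),\qquad\tilde\chi_3=\chi_3(t)\chi_*(\theta)\chi_*(p).
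\]
Fix $\iota_+\in C_c^\infty(0,\pi)$ and $\iota_-\in C_c^\infty(\pi,2\pi)$, such that $\iota_\pm^2$ have mean $4\pi$ on $(0,2\pi)$. We use three classes of profiles:
\begin{itemize}
\item $\cN$ consists of the elements of $\omega^2\cP$ that are independent of $\vartheta$;
\item $\cS$ consists of the elements of $\cN$ that depend only on $(x,t)$;
\item $\cW$ consists of the products $\omega(X(s),s)e^{-\Gamma}g$, where $g\in\cP$ is a trigonometric polynomial in $\vartheta$ of zero mean, supported where $y'\in\operatorname{supp}\iota_\pm$ and $s\in\operatorname{supp}\chi_2$.
\end{itemize}
All of them are required to be supported in the union of the trajectories that meet $\operatorname{supp}\tilde\chi_2$, which lies in $\cT(r+4d)$. The notation $O(\lambda)$ refers to the bounds that define the relevant class. By Lemma~\ref{lem:growth} and \eqref{eq:weight},
\begin{equation}\label{eq:envelope}
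\omega(X(s),s)e^{-\Gamma}\in\omega\,(\sigma^2/\jt)\,\cP .
\end{equation}
Hence $\cN+\cW$ is closed under multiplication.

We split a profile as $g=[g]_0+[g]_1+[g]_2+[g]_3$. Here $[g]_0$ is the mean in $(y,y',\vartheta)$, $[g]_0+[g]_1$ is the mean in $(y',\vartheta)$, and $[g]_0+[g]_1+[g]_2$ is the mean in $\vartheta$. The \emph{realization} of $g\in\cN+\cW$ is
\[
g^\sharp(x,t)=g(x,t,nY,n^2Y,K\Phi_\pm(x,t;s)).
\]
When $y=nY$ and $y'=n^2Y$, we have $s\in(2\pi/n)\ZZ$, and both $s$ and the sign are locally constant on the support of $[g]_3$. So $g^\sharp$ is smooth, and each of its derivatives costs at most $K$. Under realization $D_t$ corresponds to $D_t$, while $\nabla$ corresponds to
\begin{equation}\label{eq:lift}
\nabla_x+n\nabla Y(\partial_y+n\partial_{y'})+K\xi\,\partial_\vartheta .
\end{equation}
We let $D$, $N$, $\cL$, and $\cQ$ act on profiles through \eqref{eq:lift}. The linear operators commute with the splitting, and $[\cQ\tilde\phi]_0=\dv[N\tilde\phi\,D\tilde\phi]_0$.

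For $b=[b]_i$, with $i=1,2,3$, define respectively
\[
S_1b=\frac{\partial_y^{-4}b}{n^4D(\nabla Y)},\qquad S_2b=\frac{\partial_{y'}^{-4}b}{n^8D(\nabla Y)},\qquad S_3b=\frac{\partial_\vartheta^{-4}b}{K^4D(\xi)} .
\]
Define also
\[
G_Yb=\int_{t_-}^t\exp\Big(-\int_{t'}^t\gamma_Y\Big)\chi_1b\,dt',\qquad Gb=e^{-\Gamma}\int_s^te^{\Gamma}b\,dt',
\]
so that $(D_t+\gamma_Y)G_Yb=\chi_1b$ and $(D_t+\gamma)Gb=b$.

\begin{lemma}\label{lem:fast}
The operator $G$ is bounded on $\cW$. The operator $G_Y$ is bounded on $\cN$, and commutes with the splitting. For $b\in\cW$,
\[
DS_3b=b+O(n^{-7}),\qquad NS_3b=M(\xi)b+O(n^{-7}),\qquad{\mathcal E}_3b:=(\cL S_3-D_t-\gamma)b=O(n^{-6}).
\]
For $b=[b]_i\in\cN$, with $i=1,2$,
\[
DS_ib=O(1),\qquad NS_ib=O(\Lambda),\qquad{\mathcal E}_ib:=(\cL S_i-D_t-\gamma_Y)b=O(\Lambda\sigma).
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:fast}]
The factor $\omega(X(s),s)$ is constant along trajectories. So $G$ acts on the factor $g\in\cP$ by integration from $s$ to $t$, which preserves $\cP$. In $G_Y$ we substitute $t'=t-\lambda$. The derivative $\partial_t+\partial_y$ then passes under the integral, and there is no boundary term because of $\chi_1$. The weight $\omega^2$ is preserved by \eqref{eq:weight} and \eqref{eq:dampY}, since $A\ge2m$.

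On $\cW$ the operator \eqref{eq:lift} is $K\xi\partial_\vartheta+O(n^2)$. Division by $D(\xi)$ costs $\sigma^{-4}\le n$, and $D_t$ costs $\sigma^{-3}\le n$. As $K=n^{10}$, the first group of estimates follows. For $i=2$ the operator \eqref{eq:lift} is $n^2\nabla Y\partial_{y'}+O(n\sigma^{-3})$, and for $i=1$ it is $n\nabla Y\partial_y+O(\Lambda)$. Division by $D(\nabla Y)$ costs $\Lambda$. So $DS_ib-b$ and $NS_ib-M(\nabla Y)b$ are $O(\Lambda\sigma^{-3}/n)$, and ${\mathcal E}_ib=O(\Lambda\sigma^{-6}/n)=O(\Lambda\sigma)$.
\end{proof}

\subsection{The averaged part of the equation}
We first compute the flux of a superposition of pulses. Its leading part lies in a narrow cone around $e_1\times\nabla\theta$, which explains the form of \eqref{eq:sub}.

\begin{lemma}\label{lem:flux}
There are functions $c_\pm(x,t)\in\cP$, with $c_\pm\approx1$ on $\operatorname{supp}\tilde\chi_2$, such that for every $g\in\cS$ supported in $\operatorname{supp}\tilde\chi_2$ we have, in $\cS$,
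\begin{align}
\int g(X(s),s)e^{-2\Gamma}\,ds&=O(\sigma^2),\label{eq:energy}\\
{\mathcal J}:=\int g(X(s),s)e^{-2\Gamma}M(\xi)\,ds&=c_\pm\,g\,(e_1\pm\sigma e_2)\times\nabla\theta+O(\sigma^2\Lambda).\label{eq:flux}
\end{align}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:flux}]
By \eqref{eq:envelope}, the integrand in \eqref{eq:energy} lies in $\omega^2(\sigma^2/\jt)^2\cP$. Under the integral, $\partial_t$ may be replaced by $\partial_t+\partial_s$. This proves \eqref{eq:energy}.

We compute three components of ${\mathcal J}$. Since $D_t\Gamma=\gamma$, the function ${\mathcal J}\cdot\nabla\theta$ is $-\frac12D_t$ of the left side of \eqref{eq:energy}, hence $O(\sigma^2\Lambda)$. Since $M(\xi)\cdot\xi=0$ and $\xi=e_1\pm\sigma e_2+O(\tau)$, we have $M(\xi)\cdot(e_1\pm\sigma e_2)\in\cP$. Hence ${\mathcal J}\cdot(e_1\pm\sigma e_2)=O(\sigma^2)$. For the third component let
\[
m_\pm=\int\chi_1(s)e^{-2\Gamma}M_3(\xi)\,ds\in\cP .
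\]
The integrand is nonnegative, and $e^{-2\Gamma}M_3(\xi)\approx\sigma^{-2}$ for $|\tau|\le\sigma^2$. So $m_\pm\approx1$ on $\operatorname{supp}\tilde\chi_2$. By \eqref{eq:weight}, the difference $g(X(s),s)-g(x,t)$ lies in $\Lambda\jt(\jt/\sigma^2)^{2m}\omega^2\cP$. As $2A-2m\ge2$, it follows that ${\mathcal J}_3=m_\pm g+O(\sigma^2\Lambda)$.

The vectors $e_1\pm\sigma e_2$, $\nabla\theta$, and $e_3$ have determinant $\partial_2\theta\mp\sigma\partial_1\theta\approx1$. Thus \eqref{eq:flux} holds with $c_\pm=m_\pm/(\partial_2\theta\mp\sigma\partial_1\theta)$.
\end{proof}

Write $dx={\mathfrak j}\,dx_1\,d\theta\,dp$, and let $\zeta=\zeta_0(p)/(2\pi{\mathfrak j})$, so that $\cI\zeta=1$. From \eqref{eq:di} and the symmetry of $D$ we obtain, for $g$ supported in the tube,
\begin{equation}\label{eq:dual}
\int_{\{\theta>\eta\}}Dg\,dx=\sum_{i=1}^4(-\partial_\eta)^{i-1}\cI(d_ig).
\end{equation}

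\begin{lemma}\label{lem:slow}
{\rm(i)} There are bounded linear operators $\Psi_1,\Psi_2$ on $\cS$, with values supported in the coordinate box that supports $\tilde\chi_3$, such that
\[
\tilde\chi_3g=\dv\big((\Psi_1g\,e_1+\Psi_2g\,e_2)\times\nabla\theta\big)+\cI(\tilde\chi_3g)(\theta,t)\,\zeta .
\]
{\rm(ii)} There is a linear operator $B$ with the following property. If $|\partial^if(\eta,t)|\lesssim\Lambda^i\omega_0^2\omega_*(\eta)^2$ for all $i$, then $Bf\in\cS$, and
\[
\int_{\{\theta>\eta\}}DBf\,dx=\chi_3(t)\chi_*(\eta)f(\eta,t).
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:slow}]
(i) We use the coordinates $(x_1,\theta,p)$, which by (H1) preserve the bounds defining $\cS$. Let $\bar g$ be the mean in $x_1$ of ${\mathfrak j}\tilde\chi_3g$. Define a vector field $Z=Z^1\partial_{x_1}+Z^p\partial_p$ by
\[
{\mathfrak j}Z^1=\partial_{x_1}^{-1}({\mathfrak j}\tilde\chi_3g-\bar g),\qquad{\mathfrak j}Z^p=\int_{-\infty}^p\Big(\bar g-\zeta_0\int\bar g\Big)\,dp' .
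\]
Then $\dv Z=\tilde\chi_3g-\cI(\tilde\chi_3g)\zeta$. The last integrand has integral zero, so $Z$ has the stated support. The weight is preserved because $\omega_*(p)$ decreases in $|p|$. The field $Z$ is tangent to the level surfaces of $\theta$. Therefore $Z=(\Psi_1g\,e_1+\Psi_2g\,e_2)\times\nabla\theta$, where $\Psi_1g=-Z_2/\partial_3\theta$ and $\Psi_2g=Z_1/\partial_3\theta$ in terms of the Cartesian components of $Z$.

(ii) Using (G2), let
\[
Bf=\chi_3(t)\chi_*(\theta)f(\theta,t)\,\zeta_0(p)\sum_{l=1}^4({\mathcal G}^{-1})_{1l}(\theta,t)\,d_l .
\]
Then $\cI(d_1Bf)=\chi_3\chi_*f$, and $\cI(d_iBf)=0$ for $i=2,3,4$. The claim follows from \eqref{eq:dual}.
\end{proof}

\subsection{The nonlinear problem}
We can now combine these lemmas.

\begin{proof}[Proof of Proposition~\ref{prop:correct}]
\emph{Step 1: the ansatz.} The unknowns are $\beta_\pm\in\omega^{-2}\cS$, supported in the box of $\tilde\chi_3$, together with $\psi\in\cS$, $b_i=[b_i]_i\in\cN$ for $i=1,2$, and $b_3\in\cW$. We set
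\begin{gather*}
\alpha_\pm=\Big(\frac{\delta}{2c_\pm}\Big)^{1/2}\tilde\chi_2\,\omega\,(1+\beta_\pm),\qquad
b_*=\sum_\pm\iota_\pm(y')\,\alpha_\pm(X(s),s)\,e^{-\Gamma}\cos\vartheta,\\
\tilde\phi=S_3(b_*+b_3)+S_2b_2+S_1b_1+\psi,\qquad w=D\tilde\phi,\qquad v=N\tilde\phi .
\end{gather*}
Note that $(D_t+\gamma)b_*=0$. For a large integer $i_0$, define
\begin{gather*}
{\mathcal R}=[vw]_0-\sum_\pm c_\pm\alpha_\pm^2\,(e_1\pm\sigma e_2)\times\nabla\theta,\qquad g=F+\cL\psi+\dv{\mathcal R},\\
{\mathcal C}=\sum_{i=2}^{i_0}\frac1{i!}(-\partial_\eta)^{i-2}\,\cI[w^i]_0 .
\end{gather*}
We wish to solve the system
\begin{align}
b_3&=-G\big({\mathcal E}_3(b_*+b_3)+[\cQ\tilde\phi]_3\big),\label{eq:s1}\\
b_i&=-G_Y\big({\mathcal E}_ib_i+[\cQ\tilde\phi]_i\big),\qquad i=1,2,\label{eq:s2}\\
\beta_\pm&=-\frac{\beta_\pm^2}2-\frac{\Psi_1g\pm\sigma^{-1}\Psi_2g}{2\delta\omega^2},\label{eq:s3}\\
\psi&=-B\big(E[\phi]+{\mathcal C}\big).\label{eq:s4}
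\end{align}

\emph{Step 2: approximate solution of the system.} Normalize the unknowns as
\[
\Xi=\Big(\frac{b_3}{\delta^{1/2}n^{-3}},\ \frac{b_1}{\delta^{3/4}},\ \frac{b_2}{\delta^{3/4}},\ \frac{\beta_\pm}{\sigma^{1/4}},\ \frac{\psi}{\delta\sigma^{3/2}}\Big),
\]
and suppose that $\Xi=O(1)$. By Lemma~\ref{lem:fast},
\[
w=b_*+O(\delta^{1/2}n^{-3}),\qquad v=M(\xi)b_*+O(\delta^{1/2}n^{-2}),\qquad\cQ\tilde\phi=O(\delta K^2)
\]
in $\cN+\cW$. By the normalization of $\iota_\pm$, the means $[b_*^2]_0$ and $[M(\xi)b_*^2]_0$ are the sums over $\pm$ of the integrals in Lemma~\ref{lem:flux}, with $\alpha_\pm^2$ in place of $g$. Using that lemma and (H4), we obtain
\[
{\mathcal R}=O(\delta\sigma^2\Lambda),\qquad E[\phi]+{\mathcal C}=O(\delta\sigma^2),\qquad g=O(\delta\sigma^{3/2}\Lambda^5).
\]
After normalization, the right sides of \eqref{eq:s1}--\eqref{eq:s4} are therefore, respectively,
\[
O(n^{-3}+\delta^{1/2}K^3),\qquad O(\Lambda\sigma+\delta^{1/4}K^2),\qquad O(\sigma^{1/4}\Lambda^5),\qquad O(\sigma^{1/2}).
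\]
Each of these is $O(\Lambda^{-1})$.

The system has the form $\Xi={\mathcal M}(\Xi)$, where ${\mathcal M}$ is a polynomial map. The estimates above were obtained by applying linear operators to products, so they hold for each multilinear term of ${\mathcal M}$ separately. Hence the iterates $\Xi_0=0$, $\Xi_{l+1}={\mathcal M}(\Xi_l)$ satisfy
\[
\Xi_l=O(\Lambda^{-1}),\qquad\Xi_{l+1}-\Xi_l=O(\Lambda^{-l-1}),
\]
with constants depending on $l$. We stop at a large $l$. Then \eqref{eq:s1}--\eqref{eq:s4} hold up to negligible errors, which remain negligible after realization. The function required in the proposition is $\tilde\phi^\sharp$. It has the stated support, and it satisfies \eqref{eq:size}.

Let $t\in I'\cap(2\pi/n)\ZZ$. On the circle $\{z=p=0\}$ the phase $Y$ winds once, so the circle crosses a slab on which $s=t$. There $\Gamma=0$ and
\[
w^\sharp=\iota_\pm(n^2Y)\,\alpha_\pm\cos\big(K(x_1\pm\sigma x_2)\big)+O(\delta^{1/2}n^{-3}\omega_0).
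\]
Since $K\gg n^2$, this gives the lower bound on the oscillation.

\emph{Step 3: the residual.} From now on $t\in I'$. By \eqref{eq:s1} and \eqref{eq:s2}, the components $[\cdot]_1$, $[\cdot]_2$, and $[\cdot]_3$ of the right side of \eqref{eq:residual} are negligible. Since
\[
c_\pm\alpha_\pm^2=\tfrac12\delta\tilde\chi_2^2\omega^2+\delta\omega^2\big(\beta_\pm+\tfrac12\beta_\pm^2\big),
\]
equation \eqref{eq:s3} and Lemma~\ref{lem:slow}(i) show that, up to negligible terms, its mean is
\[
\cI(\tilde\chi_3g)\,\zeta+(1-\tilde\chi_3)g+\dv\big((\delta\tilde\chi_2^2\omega^2-\varrho_\delta)\,e_1\times\nabla\theta\big).
\]
The last two terms are supported where $\omega\lesssim e^{-1/(2d)}$, so they are negligible. Writing $f=\cI(\tilde\chi_3g)$, we conclude that
\begin{equation}\label{eq:almost}
F[\phi+\tilde\phi^\sharp,\varrho']=f(\theta,t)\,\zeta+\text{negligible},\qquad\|f\|_{C^i}\lesssim\Lambda^i .
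\end{equation}

\emph{Step 4: the distribution function.} Apply Taylor's formula in $\lambda$ to $\int(\theta+\lambda w^\sharp-\eta)_+\,dx$, and use \eqref{eq:dual}. This gives
\[
E[\phi+\tilde\phi^\sharp]-E[\phi]=\sum_{i=1}^4(-\partial_\eta)^{i-1}\cI(d_i\tilde\phi^\sharp)+\sum_{i=2}^{i_0}\frac{(-\partial_\eta)^{i-2}}{i!}\,\cI\big((w^i)^\sharp\big),
\]
with a remainder which is $O((\delta^{1/2}K)^{i_0}K^{R'})$ in $C^{R'}$, and hence negligible.

In each term the profile may be replaced by its mean. Indeed, by (G1) and the proof of Lemma~\ref{lem:growth}, the derivatives of $Y$ and $\Phi_\pm$ with respect to $x_1$, at fixed $(\theta,p)$, are at least $1/2$. An integration by parts in $x_1$ therefore gains a factor $\Lambda/n$, $\sigma^{-3}/n$, or $n^2/K$ on the components $[\cdot]_1$, $[\cdot]_2$, or $[\cdot]_3$ respectively, and it can be repeated. Thus, up to negligible terms,
\[
E[\phi+\tilde\phi^\sharp]=E[\phi]+\int_{\{\theta>\eta\}}D\psi\,dx+{\mathcal C}=(1-\chi_*(\eta))\big(E[\phi]+{\mathcal C}\big),
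\]
by \eqref{eq:s4} and Lemma~\ref{lem:slow}(ii). The right side is negligible.

\emph{Step 5: the function $f$ is negligible.} By \eqref{eq:E}, \eqref{eq:almost}, and Step 4, the integral of $f(\theta,t)\zeta$ over $\{\theta+w^\sharp>\eta\}$ is $O(\Lambda^{-R'})$, with $R'$ as large as we wish. This integral equals $\int_\eta^\infty f\,d\eta'+O(\delta^{1/2}\|f\|_{C^0})$. Let $S=\sup_{\eta,t}|\int_\eta^\infty f\,d\eta'|$. Interpolation with the bound in \eqref{eq:almost} gives $\|f\|_{C^0}\lesssim\Lambda S^{1-1/R'}$. Therefore
\[
S\lesssim\Lambda^{-R'}+\delta^{1/2}\Lambda\,S^{1-1/R'} .
\]
Since $\delta^{1/2}\Lambda\le\Lambda^{-1}$, it follows that $S\lesssim\Lambda^{-R'}$. Interpolating once more, we find that $f$ is negligible. Together with \eqref{eq:almost} and Step 4, this proves \eqref{eq:small}.
\end{proof}

\appendix
\section{On the existence of planar subsolutions}

In this appendix all functions are independent of $x_1$. Let $\varrho^\flat$ be odd in $x_3$, and let $\theta^\flat$ solve the linear transport equation
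\begin{equation}\label{eq:flat}
\partial_t\theta^\flat+(\nabla\varrho^\flat\times e_1)\cdot\nabla\theta^\flat=0,\qquad\theta^\flat(\cdot,0)=\Th_0 .
\end{equation}

\begin{lemma}\label{lem:planar}
Let $\Th_0\in\cX$. There is $T>0$ such that, whenever $\|\varrho^\flat\|_{C^{12}}\le1$, the system
\begin{equation}\label{eq:labels}
\partial_ta+\bar U\cdot\nabla a=0,\qquad a(\cdot,0)=(x_2,x_3),\qquad\bar U=M\bar\Th,\qquad\bar\Th=\theta^\flat(a,t),
\end{equation}
has a solution on $[0,T]$. The function $\bar\Th$ is odd in $x_3$ and satisfies \eqref{eq:sub}, and
\begin{equation}\label{eq:close}
|\bar\Th-\Th_0(a)|\lesssim\sup_t|\nabla\varrho^\flat(a,t)|,
\end{equation}
where the supremum is taken at a fixed label $a$. For each $J$ there is an increasing function $H_J$ such that, if $\|\varrho^\flat\|_{C^{J+6}}\le S$, then $H_J(S)$ bounds the $C^J$ norms of $\bar\Th$, $\bar U$, $a$, and of $g(a,t)$ for every $g$ with $\|g\|_{C^J}\le S$. As $\|\varrho^\flat\|_{C^{12}}\to0$, the solution converges in $C^5$ to the one with $\varrho^\flat=0$.
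\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:planar}]
Since $D(0,k_2,k_3)\gtrsim|k|^4$, the operator $M$ is bounded on $H^s(\TT^2)$, and $(\bar U_2,\bar U_3)$ is divergence-free. Let $\tilde a=a-(x_2,x_3)$. For an integer $s\ge3$, the usual commutator and composition estimates (cf.~\cite{MB}) give
\begin{align*}
\frac d{dt}\|\tilde a\|_{H^s}&\lesssim\|\nabla\bar U\|_{L^\infty}\|\tilde a\|_{H^s}+(1+\|\nabla\tilde a\|_{L^\infty})\|\bar U\|_{H^s},\\
\|\bar U\|_{H^s}&\le C\big(\|\tilde a\|_{H^3},\|\theta^\flat\|_{C^s}\big)\,(1+\|\tilde a\|_{H^s}).
\end{align*}
For $s=3$ these estimates close on an interval $[0,T]$ that depends only on $\Th_0$. For larger $s$ they are linear in the highest norm. For two solutions we have
\[
\frac d{dt}\|a-a'\|_{L^2}\lesssim\|a-a'\|_{L^2}+\|\theta^\flat-\theta'^\flat\|_{C^0}.
\]
The standard iteration scheme therefore produces a unique solution of \eqref{eq:labels}, and uniqueness gives the symmetry in $x_3$. Time derivatives are estimated from the equation. Taking $s=J+3$ yields $H_J$, and interpolating the $L^2$ estimate with the bound in $C^6$ yields the convergence.

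Finally, $a(\cdot,t)$ preserves area, and hence it preserves the Jacobian $(\nabla\varrho^\flat\times e_1)\cdot\nabla\theta^\flat$. Thus \eqref{eq:flat} turns into \eqref{eq:sub}. Integrating \eqref{eq:flat} in time at a fixed label gives \eqref{eq:close}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CDP} A. Cheskidov, M. Dai, and S. Palasek, \emph{Instantaneous Type I blow-up and non-uniqueness of smooth solutions of the Navier--Stokes equations}, arXiv:2511.09556.

\bibitem{CP} M. P. Coiculescu and S. Palasek, \emph{Non-uniqueness of smooth solutions of the Navier--Stokes equations from critical data}, Invent. Math. (2025).

\bibitem{DaSz} S. Daneri and L. Sz\'ekelyhidi Jr., \emph{Non-uniqueness and h-principle for H\"older-continuous weak solutions of the Euler equations}, Arch. Ration. Mech. Anal. 224 (2017), 471--514.

\bibitem{DS} C. De Lellis and L. Sz\'ekelyhidi Jr., \emph{Dissipative continuous Euler flows}, Invent. Math. 193 (2013), 377--407.

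\bibitem{FRV} S. Friedlander, W. Rusin, and V. Vicol, \emph{On the supercritically diffusive magneto-geostrophic equations}, Nonlinearity 25 (2012), 3071--3097.

\bibitem{FSW} S. Friedlander, A. Suen, and F. Wang, \emph{Ill/well-posedness of non-diffusive active scalar equations with physical applications}, arXiv:2212.01835.

\bibitem{FV0} S. Friedlander and V. Vicol, \emph{Global well-posedness for an advection-diffusion equation arising in magneto-geostrophic dynamics}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 28 (2011), 283--301.

\bibitem{FV} S. Friedlander and V. Vicol, \emph{On the ill/well-posedness and nonlinear instability of the magneto-geostrophic equations}, Nonlinearity 24 (2011), 3019--3042.

\bibitem{Gromov} M. Gromov, \emph{Partial differential relations}, Springer, 1986.

\bibitem{Hormander} L. H\"ormander, \emph{Remarks on Holmgren's uniqueness theorem}, Ann. Inst. Fourier 43 (1993), 1223--1251.

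\bibitem{IV} P. Isett and V. Vicol, \emph{H\"older continuous solutions of active scalar equations}, Ann. PDE 1 (2015); arXiv:1405.7656.

\bibitem{Lear} D. Lear, \emph{On the non-diffusive magneto-geostrophic equation}, arXiv:1810.09283.

\bibitem{LR} Z. Lei and X. Ren, \emph{Finite-time blowup for Navier--Stokes with smooth forcing, Part II: Residual correction via oscillatory pulses}, arXiv:2611.06869.

\bibitem{MB} A. J. Majda and A. L. Bertozzi, \emph{Vorticity and incompressible flow}, Cambridge University Press, 2002.

\bibitem{Metivier} G. M\'etivier, \emph{Counterexamples to Holmgren's uniqueness for analytic non linear Cauchy problems}, Invent. Math. 112 (1993), 217--222.

\bibitem{Moffatt} H. K. Moffatt, \emph{Magnetostrophic turbulence and the geodynamo}, in IUTAM Symposium on Computational Physics and New Perspectives in Turbulence, Springer, 2008, 339--346.

\bibitem{Nash1} J. Nash, \emph{$C^1$ isometric imbeddings}, Ann. of Math. 60 (1954), 383--396.

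\bibitem{Nash2} J. Nash, \emph{The imbedding problem for Riemannian manifolds}, Ann. of Math. 63 (1956), 20--63.

\bibitem{Orr} W. M'F. Orr, \emph{The stability or instability of the steady motions of a perfect liquid and of a viscous liquid}, Proc. Roy. Irish Acad. A 27 (1907), 9--138.

\bibitem{Shvydkoy} R. Shvydkoy, \emph{Convex integration for a class of active scalar equations}, J. Amer. Math. Soc. 24 (2011), 1159--1174.

\end{thebibliography}

\end{document}
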